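\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\title{Monge--Amp\`ere exhaustions and algebraicity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}

\begin{document}

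\begin{abstract}
Let $X$ be a complex manifold with a smooth strictly plurisubharmonic exhaustion $\tau$ whose logarithm solves the homogeneous complex Monge--Amp\`ere equation outside a compact set. We prove that $X$ is an affine algebraic variety, and that its regular functions are the holomorphic functions of polynomial growth in $\tau$. This answers a question of Burns. Burns and Leung had treated the case where the Monge--Amp\`ere foliation has closed leaves and is locally trivial near infinity; we make no assumption on the foliation. The main step is a uniform lower bound for the contact action carried by an end of an analytic curve in $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Whether an open complex manifold is algebraic is a question about its behavior outside large compact sets. For a Riemann surface there is a simple test. If a harmonic function without critical points exhausts the surface near infinity, then there are finitely many ends, each of them is a punctured disc, and the surface is an affine curve. This article establishes the corresponding statement in every dimension.

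Let $X$ be a connected complex manifold of dimension $n$. By a \emph{Monge--Amp\`ere exhaustion} of $X$ we mean a smooth, proper, strictly plurisubharmonic function $\tau\colon X\to[0,\infty)$ such that $u=\log\tau$ satisfies
\begin{equation}\label{eq:MA}
(dd^cu)^n=0
\end{equation}
outside a compact set. Burns asked whether such a function forces $X$ to be affine algebraic, with polynomials characterized by their growth in $\tau$. The problem goes back to \cite{GK,Stoll,Burns}, and we use its formulation in \cite[\S1]{BL}. The answer is yes.

\begin{main}
A connected complex manifold $X$ with a Monge--Amp\`ere exhaustion $\tau$ is a smooth affine algebraic variety with coordinate ring
\[
\{f\in\cO(X^{\mathrm{an}}) : |f|\le C(1+\tau)^k\text{ for some }C,k\}.
\]
\end{main}

Equation \eqref{eq:MA} defines a foliation by Riemann surfaces near infinity \cite{BK}. Its trace on a level set of $u$ is the Reeb flow of the contact form $\theta=d^cu$. Burns and Leung \cite{BL} proved the theorem when the leaves are closed and the foliation is locally trivial near infinity. In that case one compactifies $X$ by adding a point to each leaf, and the boundary is a smooth ample divisor. In general there is no such space of leaves, see Example \ref{ex:weights}.

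Two other situations have been studied. If $\tau$ has a zero and \eqref{eq:MA} holds wherever $\tau>0$, then $X\simeq\CC^n$ by Stoll's theorem \cite{Stoll,Burns}. For entire Grauert tubes \cite{LS,GS}, algebraicity was announced in the preprint \cite{AB}, but the later literature treats it as a conjecture. Song \cite{Song} proved it after removal of a hypersurface. These tubes are a special case of our setting (Example \ref{ex:tubes}). They come with a real structure, a Riemannian metric and entire leaves, and a general Monge--Amp\`ere exhaustion provides none of these.

There is also Demailly's affineness criterion \cite{Dem85}, which builds on work of Mok \cite{Mok}. It requires a lower bound for the Ricci curvature. Equation \eqref{eq:MA} controls this curvature only in the direction of the leaves, so the criterion does not apply directly. We shall verify its hypothesis at the very end, after $X$ has been compactified by other means.
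\vspace{0.1in}

Our starting point is the graded ring $P$ of pluricanonical forms of polynomial growth. No curvature assumption is needed to construct such forms. The Schwarz lemma along the leaves, a tool used in this context by Burns \cite{Burns} and by Lempert and Sz\H{o}ke \cite{LS}, bounds their number. Siegel's counting argument then shows that their ratios form the function field of an algebraic variety $W$ of dimension $n$, and that the complement $X^\circ$ of a hypersurface of $X$ embeds in $W$ as an open set.

The difficulty is to see that $W\smallsetminus X^\circ$ is algebraic. We cut it with algebraic curves and count ends. Theorem \ref{thm:gap} provides a constant $\hbar>0$ such that every closed analytic curve $\Gamma\subset X$ satisfies
\begin{equation}\label{eq:ends}
\hbar\cdot\#\{\text{ends of }\Gamma\}\ \le\ \lim_{t\to\infty}\int_{\Gamma\cap\{u=t\}}\theta .
\end{equation}
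For translation invariant almost complex structures, estimates of this kind are familiar from Hofer's theory of finite energy curves \cite{Hofer}. Here the complex structure on the contact hyperplanes may degenerate as $u\to\infty$. However, the Schwarz lemma limits its distortion at level $t$ to $1+t$, and the divergence of $\int dt/(1+t)$ is just enough to give \eqref{eq:ends}.

It follows that $W\smallsetminus X^\circ$ meets almost every curve section in a finite set, and a theorem of Oka and Nishino shows that it is a hypersurface. From there we prove that $X$ is quasi-affine with the expected ring of functions (Theorem \ref{thm:quasiaffine}). This produces the anticanonical sections that Demailly's criterion needs.

\subsubsection*{Conventions}
We put $d^c=i(\bar\partial-\partial)$, so that $d^cu=-du\circ J$. The canonical bundle of $X$ is denoted by $K$. For a section $b$ of a line bundle we write $X_b=\{b\ne0\}$. The case $n=1$ is classical, see \cite[\S1]{BL}, and we assume $n\ge2$.

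\section{Preliminaries and notation}

\subsection{The exhaustion}

\begin{num}\label{num:setup}
After multiplying $\tau$ by a constant, we may assume that \eqref{eq:MA} holds on $\{u>-2\}$. On this set let
\[
\theta=d^cu,\qquad \beta=\tau^{-1}dd^c\tau=d\theta+du\wedge\theta>0 .
\]
As $d\theta$ is degenerate, $du$ does not vanish. The form $d\theta$ is positive on the complex hyperplane field $\cH=\ker du\cap\ker\theta$. Its kernel is therefore a complex line field transverse to $\cH$, and $d\theta\ge0$. Let $\xi$ be the real vector field in this kernel with $du(\xi)=1$ and $\theta(\xi)=0$, and put $T=J\xi$. By Cartan's formula, $\xi$ and $T$ preserve $du$ and $\theta$. Hence they preserve $\cH$ and commute with each other.

We write
\[
N=\{u=0\},\qquad X^+=\{u\ge0\},\qquad \Phi_{t+ir}=\exp(t\xi+rT).
\]
The map $(p,t)\mapsto\Phi_t(p)$ identifies $N\times[0,\infty)$ with $X^+$. Under this identification $\theta$ is pulled back from a contact form on $N$, and $\beta^n=n\,dt\wedge\theta\wedge(d\theta)^{n-1}$. In particular, $X$ is diffeomorphic to the interior of a compact manifold with boundary, and $\{u<1\}$ is connected. For $p\in N$ the \emph{leaf}
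\[
\gamma_p(\zeta)=\Phi_\zeta(p),\qquad \re\zeta>-2,
\]
is a holomorphic curve with $u(\gamma_p(\zeta))=\re\zeta$.

We fix a Hermitian metric on $X$ that equals $\beta$ on $\{u\ge-1\}$. All pointwise norms and the volume form $dV$ refer to this metric.
\end{num}

\begin{num}\label{num:phi}
Put $\varphi=\log(A+\tau)$, where $A>0$ is large. On $X^+$ we have
\[
d^c\varphi=\rho\,\theta,\qquad dd^c\varphi=\rho\,d\theta+\rho(1-\rho)\,du\wedge\theta,\qquad \rho=\frac{\tau}{A+\tau}.
\]
On the compact set $\{u\le0\}$, the form $(A+\tau)dd^c\varphi=dd^c\tau-(A+\tau)^{-1}d\tau\wedge d^c\tau$ is positive for $A$ large. Thus $\varphi$ is a strictly plurisubharmonic exhaustion, equal to $u+O(1)$ on $X^+$. Stokes' formula gives
\begin{equation}\label{eq:volume}
\int_X(dd^c\varphi)^n=\int_N\theta\wedge(d\theta)^{n-1}<\infty .
\end{equation}
\end{num}

\subsection{Results from the literature}

\begin{num}\label{num:L2}
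\textit{$L^2$ estimates}. Let $H_\lambda$ be the Hilbert space of holomorphic $n$-forms $s$ on $X$ with $\int_X|s|^2e^{-2\lambda\varphi}dV<\infty$. Since $X$ is Stein and $\varphi$ is smooth and strictly plurisubharmonic, the $L^2$ theory of $(n,q)$-forms gives the following facts, with no hypothesis on curvature \cite{DemBook}.
\begin{enumerate}
\item For $y\in X$ there is $c_y>0$ such that $H_\lambda$ realizes every $k$-jet at $y$ when $\lambda\ge c_y(k+1)$. Given two distinct points, $H_\lambda$ realizes arbitrary values at them for $\lambda$ large.
\item If $(e_j)$ is an orthonormal basis of $H_\lambda$ and $s_0$ is a holomorphic $n$-form, then
\[
\varphi_\lambda=\frac1{2\lambda}\log\sum_j|e_j/s_0|^2
\]
converges to $\varphi$ locally uniformly on $X_{s_0}$ as $\lambda\to\infty$.
\end{enumerate}
The first is H\"ormander's theorem, applied to $2\lambda\varphi$ plus a cut-off logarithmic pole. The second is Demailly's approximation theorem: the upper bound comes from the mean value inequality, and the lower bound from Ohsawa--Takegoshi extension from a point.
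\end{num}

\begin{thm}[Hartogs, Oka, Nishino; {\cite[Chapter 4]{Nishino}}]\label{thm:ON}
Let $D\subset\CC^{n-1}$ be a ball, and let $E\subset D\times\CC$ be a closed subset, proper over $D$, whose complement is pseudoconvex. If the fibers of $E\to D$ are finite over a set of positive measure, then $E$ is an analytic subset.
\end{thm}

For a divisor $L$ on a smooth projective variety $Y$, we denote by $\mathbf B_+(L)$ its augmented base locus, and by $\epsilon(\|L\|;y)$ its moving Seshadri constant at $y$.

\begin{thm}[{\cite[\S6]{ELMNP}}]\label{thm:ELMNP}
The function $L\mapsto\epsilon(\|L\|;y)$ is continuous on $N^1(Y)_\RR$ and homogeneous of degree one. It is positive exactly when $y\notin\mathbf B_+(L)$. If the sections of a line bundle $L$ realize all $k$-jets at $y$, then $\epsilon(\|L\|;y)\ge k$.
\end{thm}

\begin{thm}[Demailly; {\cite[Th\'eor\`emes 9.1 and 9.1$'$]{Dem85}}]\label{thm:Demailly}
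Let $X$ be a connected complex manifold of dimension $n$ with finite-dimensional de Rham cohomology. Let $\varphi$ be a smooth strictly plurisubharmonic exhaustion with $\int_X(dd^c\varphi)^n<\infty$. Suppose that there are a smooth function $\psi$ and constants $a,b\ge0$ with
\[
\Ric(dd^ce^\varphi)+dd^c\psi\ge0,\qquad \psi\le a\varphi+b .
\]
Then $X$ has the structure of an affine algebraic variety for which every holomorphic function that is $O(e^{k\varphi})$ for some $k$ is regular.
\end{thm}

\section{Geometry at infinity}

\subsection{The Schwarz lemma along the leaves}

\begin{lm}\label{lm:schwarz}
Let $p\in N$.
\begin{enumerate}
\item For $v\in\cH_p$ and $t\ge0$ one has $|v|^2\le(1+t)\,|d\Phi_t(v)|^2$.
\item The line bundle $\gamma_p^*K^{-1}$ has a holomorphic frame $\Xi_p$ such that
\[
1\le|\Xi_p(\zeta)|\le|1+\zeta/2|^{n-1}\qquad(\re\zeta\ge0).
\]
\end{enumerate}
\end{lm}

\begin{proof}
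For $v\in\cH_p$, the field $d\Phi_\zeta(v)$ is a variation of $\gamma_p$ through holomorphic curves, so its $(1,0)$-part is holomorphic in $\zeta$. Consequently the kernel $\Lambda(\zeta)$ of the surjection
\[
\cH_p\otimes\CC\longrightarrow\cH^{1,0}_{\gamma_p(\zeta)},\qquad v\longmapsto (d\Phi_\zeta v)^{1,0},
\]
depends holomorphically on $\zeta$. Since $\Phi_\zeta$ preserves $d\theta$, this kernel is the $(0,1)$-space of a complex structure on $\cH_p$ compatible with $d\theta$. In a unitary basis it is thus the graph of a symmetric matrix
\[
\mu(\zeta)\colon\cH_p^{0,1}\to\cH_p^{1,0},\qquad \|\mu(\zeta)\|<1,\qquad \mu(0)=0 .
\]
The Schwarz lemma on the half-plane $\re\zeta>-1$ yields
\begin{equation}\label{eq:schwarz}
\|\mu(\zeta)\|\le\left|\frac{\zeta}{\zeta+2}\right| .
\end{equation}

Fix $\zeta$. By Takagi's factorization there is a unitary basis $(w_j)$ of $\cH_p^{1,0}$ such that $\Lambda(\zeta)$ is spanned by the vectors $\bar w_j+m_jw_j$, where $0\le m_j\le\|\mu(\zeta)\|$. The situation then splits into $n-1$ real planes. On the $j$-th plane, the quadratic form $|d\Phi_\zeta(v)|^2$ has eigenvalues $\big((1+m_j)/(1-m_j)\big)^{\pm1}$ with respect to $|v|^2$, and
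\[
|(d\Phi_\zeta w_j)^{1,0}|^2=(1-m_j^2)^{-1}.
\]
For $\zeta=t\ge0$, inequality \eqref{eq:schwarz} gives $(1+m_j)/(1-m_j)\le1+t$. This proves (1).

For (2), let $\Xi_p(\zeta)$ be the exterior product of $\xi^{1,0}$ with the image of a fixed generator of $\det\cH_p^{1,0}$, normalized by $|\Xi_p(0)|=1$. Then $|\Xi_p(\zeta)|^2=\prod_j(1-m_j^2)^{-1}$. By \eqref{eq:schwarz}, each factor lies between $1$ and $|\zeta+2|^2/(4+4\re\zeta)$.
\end{proof}

\subsection{Ends of analytic curves}

Since $N$ is compact, there is a constant $\kappa>0$ such that every smooth loop $c$ in $N$ satisfies
\begin{equation}\label{eq:isoperimetric}
\Big|\int_c\theta\Big|\le\kappa\,\mathrm{length}(c)^2 .
\end{equation}
Indeed, a short loop bounds a disc of area $O(\mathrm{length}(c)^2)$ in a coordinate chart, and for the other loops the linear bound suffices. Inequality \eqref{eq:isoperimetric} also holds for a finite union of loops, with its total length on the right. We set $\hbar=1/(4\kappa)$.

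\begin{thm}\label{thm:gap}
Let $\Sigma$ be a Riemann surface, possibly disconnected, and let $\nu\colon\Sigma\to X$ be a proper holomorphic map that is nonconstant on each component. Suppose that
\[
M=\int_\Sigma\nu^*dd^c\varphi<\infty .
\]
Then, for every $t_0\ge0$, the open set $\{u\circ\nu>t_0\}$ has at most $M/\hbar$ connected components. Moreover, every component of $\Sigma$ is parabolic.
\end{thm}

\begin{proof}
We omit $\nu^*$ from the notation. Let $\Sigma'$ be a component of $\{u>t_0\}$. By the maximum principle $u$ is unbounded on $\Sigma'$. For a regular value $t>t_0$, the set $c_t=\Sigma'\cap\{u=t\}$ is a nonempty finite union of loops. We orient it as the boundary of the sublevel set. Then $\theta$ is positive on $c_t$, and the tangent vector $e$ with $\theta(e)=1$ has the form $e=T+w$ with $w\in\cH$. Put
\[
a(t)=\int_{c_t}\theta>0,\qquad E(t)=\int_{c_t}|w|^2\,\theta .
\]
The vector $-Je=\xi-Jw$ is also tangent to $\Sigma$. Evaluating on the pair $(-Je,e)$, we find $d\theta=|w|^2\,du\wedge\theta$ on $\Sigma$ wherever $du\ne0$. Since $d\theta\ge0$, Stokes' formula and the coarea formula give
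\begin{equation}\label{eq:growth}
a(t_2)-a(t_1)\ge\int_{t_1}^{t_2}E(t)\,dt\qquad(t_0<t_1<t_2).
\end{equation}

Now move $c_t$ into $N$ by $\Phi_{-t}$. The integral of $\theta$ does not change. By Lemma \ref{lm:schwarz}(1) and the Cauchy--Schwarz inequality, the image has length at most
\[
a(t)+\big((1+t)\,a(t)E(t)\big)^{1/2}.
\]
Hence \eqref{eq:isoperimetric} gives $a\le2\kappa a^2+2\kappa(1+t)aE$, that is,
\[
1\le2\kappa\,a(t)+2\kappa(1+t)E(t).
\]
If $a(t)\le\hbar$ for all regular values $t$, then $E(t)\ge\hbar/(1+t)$ almost everywhere. By \eqref{eq:growth} the function $a$ would be unbounded, a contradiction. As $a$ is nondecreasing, we conclude that $a(t)>\hbar$ for $t$ large.

On the other hand, by \ref{num:phi},
\[
\frac{e^t}{A+e^t}\int_{\Sigma\cap\{u=t\}}\theta=\int_{\Sigma\cap\{u\le t\}}dd^c\varphi\le M .
\]
Letting $t\to\infty$ proves the first assertion. The same bound shows that $\int_{\{0\le u\le R\}}du\wedge\theta=O(R)$. So the compactly supported functions $\min\{1,(1-u/R)^+\}$ tend to $1$ while their Dirichlet integrals tend to $0$. This is parabolicity.
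\end{proof}

\section{Pluricanonical forms of polynomial growth}

\subsection{Estimates along the leaves}

\begin{df}
For $m\ge0$ and $\lambda\ge0$, let $P_m(\lambda)$ be the space of holomorphic sections $s$ of $K^m$ with $|s|=O(e^{\lambda u})$ on $X^+$. We put $P_m=\bigcup_\lambda P_m(\lambda)$, and we let $\cK$ be the field of meromorphic functions $s/s'$, where $s,s'\in P_m$ for some $m$ and $s'\neq0$.
\end{df}

Thus $P=\bigoplus_mP_m$ is a graded ring, and $P_0$ is the ring in the Main Theorem. To a section $s$ of $K^m$ and a point $p\in N$ we attach the function
\begin{equation}\label{eq:leaf-function}
s_{p,\lambda}(\zeta)=\big\langle s(\gamma_p(\zeta)),\Xi_p(\zeta)^m\big\rangle\,e^{-\lambda\zeta}\,(1+\zeta/2)^{-m(n-1)} .
\end{equation}
It is holomorphic near the half-plane $\re\zeta\ge0$. On this half-plane, Lemma \ref{lm:schwarz}(2) gives
\begin{equation}\label{eq:compare}
|s_{p,\lambda}(\zeta)|\le|s(\gamma_p(\zeta))|\,e^{-\lambda\re\zeta}\le|1+\zeta/2|^{m(n-1)}|s_{p,\lambda}(\zeta)| .
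\end{equation}

\begin{lm}\label{lm:bernstein}
Let $s$ be a holomorphic section of $K^m$ with $\int_{X^+}|s|^2e^{-2\lambda u}dV<\infty$. Then on $X^+$
\[
|s|\le(1+u/2)^{m(n-1)}e^{\lambda u}\max_N|s| .
\]
In particular, $H_\lambda\subset P_1(\lambda+1)$.
\end{lm}

\begin{proof}
The flow of $T$ preserves $u$ and $dV$. By Fubini's theorem and \eqref{eq:compare}, for almost every $p\in N$,
\[
\int_0^\infty\!\!\int_\RR\frac{|s_{p,\lambda}(t+ir)|^2}{1+r^2}\,dr\,dt<\infty .
\]
For such $p$, the mean value inequality gives $s_{p,\lambda}=O(1+|\zeta|)$ on $\re\zeta\ge1$. On the strip $0\le\re\zeta\le1$ the function is bounded, because $\{u\le1\}$ is compact. The Phragm\'en--Lindel\"of principle now shows that $|s_{p,\lambda}|\le\max_N|s|$ on the half-plane. By \eqref{eq:compare} the claim holds at the points $\gamma_p(t)$, $t\ge0$. These points are dense in $X^+$.
\end{proof}

\begin{cor}\label{cor:dimension}
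There is a constant $C$ such that $\dim P_m(\lambda)\le C(1+m+\lambda)^n$ for all $m$ and $\lambda$.
\end{cor}

\begin{proof}
Let $0\ne s\in P_m(\lambda)$, and let $M_t$ be the maximum of $|s|$ on $\{u\le t\}$. Lemma \ref{lm:bernstein}, applied with $\lambda+1$, gives $M_1\le e^{\lambda+1+mn}M_0$. Fix a point $y$ with $u(y)<0$, and suppose that $s$ vanishes to order $k$ at $y$. On a fixed small ball around $y$ we then have $|s|\le C_1^m2^{-k}M_1$. We propagate this bound by the three-circles inequality along finitely many chains of balls in the connected set $\{u<1\}$. The result is $M_0\le C_2^m2^{-\alpha k}M_1$, where $C_2$ and $\alpha>0$ do not depend on $s$, $m$ or $\lambda$. Hence $k\le C_3(1+m+\lambda)$, and $P_m(\lambda)$ injects into the space of jets of that order at $y$.
\end{proof}

The next lemma allows division by forms that have no common zero on a single level set.

\begin{lm}\label{lm:division}
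Let $\sigma$ be a holomorphic function on $X$ or a holomorphic section of $K^{-1}$. Let $b_1,\dots,b_k$ be homogeneous elements of $P$ without common zeros on $\{u=1\}$, and suppose that $\sigma b_j\in P$ for all $j$. Then $|\sigma|=O(e^{cu})$ on $X^+$ for some $c$.
\end{lm}

\begin{proof}
Choose $\lambda$ such that all the $b_j$ and $\sigma b_j$ are $O(e^{\lambda u})$. By \eqref{eq:compare} and compactness of $\{u=1\}$, there are constants $L,\delta>0$ with the following property: for each $p\in N$, one of the functions $g=(b_j)_{p,\lambda}$ satisfies $|g(1)|\ge\delta$ and $|g|\le L$ on $\re\zeta\ge0$.

Let $f=\sigma\circ\gamma_p$ in the first case and $f=(\sigma\circ\gamma_p)/\Xi_p$ in the second. Then $fg$ is bounded on the half-plane, and $|f|\le\max_N|\sigma|$ on its boundary. Both $g$ and $fg$ extend holomorphically across the imaginary axis. If $f\not\equiv0$, their canonical factorizations therefore read
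\[
g=B\,O\,e^{-a\zeta},\qquad fg=B'\,O'\,e^{-a'\zeta},
\]
with Blaschke products $B,B'$, outer functions $O,O'$, and $a,a'\ge0$. Since $f$ is holomorphic, $B$ divides $B'$. The outer function $O'/O$ has the same modulus as $f$ on the boundary. It follows that
\[
|f(\zeta)|\le e^{a\re\zeta}\max_N|\sigma| .
\]
Finally, $\delta\le|g(1)|\le Le^{-a}$ bounds $a$ independently of $p$. We conclude by taking $\zeta$ real and using Lemma \ref{lm:schwarz}(2).
\end{proof}

\subsection{The function field}

By \ref{num:L2}(1) and Lemma \ref{lm:bernstein}, ratios of elements of $P_1$ separate points and give local coordinates at every point. In particular, $\cK$ contains $n$ algebraically independent elements.

\begin{prop}\label{prop:field}
Let $x_1,\dots,x_n\in\cK$ be algebraically independent. There is an integer $l$ such that every ratio $f$ of two elements of $P_m(\lambda)$ satisfies a nonzero polynomial relation
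\[
Q(x,f)=0,\qquad \deg_fQ\le l,\qquad \deg_xQ\le l\lceil1+m+\lambda\rceil .
\]
Consequently $\cK$ is a finite extension of $\CC(x_1,\dots,x_n)$.
\end{prop}

\begin{proof}
Write $x_i=a_i/a_0$ with $a_0,\dots,a_n\in P_{m_0}(\lambda_0)$, and $f=b_1/b_0$. Let $l\ge1$ and $k=l\lceil1+m+\lambda\rceil$. The sections
\[
a_0^kb_0^l\,x^\alpha f^j,\qquad |\alpha|\le k,\quad 0\le j\le l,
\]
lie in $P_{km_0+lm}(k\lambda_0+l\lambda)$. By Corollary \ref{cor:dimension}, this space has dimension at most $C'k^n$, where $C'$ is independent of $l$, $m$ and $\lambda$. There are more than $lk^n/n!$ such sections, so they are linearly dependent once $l\ge n!\,C'$. Thus the elements of $\cK$ have bounded degree over $\CC(x)$, and the last assertion follows from the primitive element theorem.
\end{proof}

\begin{num}\label{num:injective}
Let $W$ be any variety with function field $\cK$, and let $j\colon X\dashrightarrow W$ be the associated meromorphic map. Then $j$ is injective on the open set where it is a local biholomorphism. Indeed, if two points of that set had the same image, no element of $\cK$ that is holomorphic at both could separate them. The complement of this open set lies in a proper analytic subset of $X$.
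\end{num}

\begin{lm}\label{lm:rational}
Every element of $P_1$ is the pullback of a rational $n$-form on $W$.
\end{lm}

\begin{proof}
Choose $s_0,\dots,s_n\in P_1$ such that the $x_i=s_i/s_0$ are local coordinates at some point, and write $dx=dx_1\wedge\dots\wedge dx_n$. The Wronskian $w=s_0^{n+1}dx$ is a holomorphic section of $K^{n+2}$. By \ref{num:injective}, the map $x$ is at most $[\cK:\CC(x)]$-to-one outside a set of measure zero. The pullback of the Fubini--Study volume form therefore has finite integral, which means that
\[
\int_X\frac{|w|^2}{(\sum_i|s_i|^2)^{n+1}}\,dV<\infty .
\]
Lemma \ref{lm:bernstein} gives $w\in P_{n+2}$. Hence $dx/s_0=w/s_0^{n+2}$ belongs to $\cK$, and so does $s/dx$ for every $s\in P_1$.
\end{proof}

\section{Algebraization}

\subsection{Affine charts}

\begin{num}\label{num:chart}
Fix $y\in X$ and $s_0\in P_1$ with $s_0(y)\ne0$. The ring $R=\bigcup_mP_m/s_0^m$ has fraction field $\cK$. It is integrally closed. Indeed, if $f\in\cK$ is integral over $R$, then for $k$ large $s_0^kf$ satisfies a monic homogeneous equation with coefficients in $P$, so it is holomorphic and of polynomial growth.

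We may therefore choose a finitely generated normal subalgebra $R_0\subset R$, with fraction field $\cK$, that contains local coordinates at $y$. The holomorphic map $j\colon X_{s_0}\to\Spec R_0$ is an immersion at $y$. Its target is normal of dimension $n$, hence analytically locally irreducible, so $j$ is a local biholomorphism at $y$. By Lemma \ref{lm:rational} there is a smooth principal open neighborhood
\[
W=\Spec R_0[1/g]
\]
of $j(y)$ on which $s_0$ is a regular $n$-form without zeros.

Let $X^\circ=j^{-1}(W)$. Since $s_0$ vanishes neither on $X^\circ$ nor on $W$, the map $j\colon X^\circ\to W$ is a local biholomorphism. By \ref{num:injective} it is an open embedding, and we regard $X^\circ$ as a subset of $W$. For $k$ large, $b=s_0^kg$ belongs to $P$ and $X^\circ=X_b$. In particular, $X^\circ$ is Stein. Every regular function on $W$ is the quotient of an element of $P$ by a power of $b$.

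We choose a finite morphism $x\colon W\to\CC^n\subset\PP^n$, and denote its degree by $d$. For a general line $\ell\subset\PP^n$, the curve $C_\ell=x^{-1}(\ell)$ is smooth and irreducible by Bertini's theorem. Let $\bar C_\ell$ be its smooth completion.
\end{num}

\begin{lm}\label{lm:mass}
For almost every line $\ell$ one has $\int_{C_\ell\cap X^\circ}dd^c\varphi<\infty$.
\end{lm}

\begin{proof}
Let $\lambda$ be a large integer, $s\in H_\lambda$ and $f=s/s_0$. Proposition \ref{prop:field} gives a relation $Q(x,f)=0$ with $\deg_xQ\le c\lambda$, where $c$ is independent of $s$ and $\lambda$. If $Q$ does not vanish identically over $\ell$, then $f|_{\bar C_\ell}$ has degree at most $dc\lambda$. By Fubini's theorem, for almost every $\ell$ this bound holds for all $\lambda$ and almost all $s\in H_\lambda$.

For such a line, the map from $\bar C_\ell$ to projective space defined by the finite-dimensional space $H_\lambda$ has degree at most $dc\lambda$. With the notation of \ref{num:L2}(2), this gives
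\[
\int_{C_\ell\cap X^\circ}dd^c\varphi_\lambda\le2\pi dc .
\]
The positive measures $dd^c\varphi_\lambda$ converge weakly to $dd^c\varphi$ on $C_\ell\cap X^\circ$, so the bound passes to the limit.
\end{proof}

\begin{prop}\label{prop:slices}
For almost every line $\ell$ that meets $x(X^\circ)$, the set $C_\ell\smallsetminus X^\circ$ is finite.
\end{prop}

\begin{proof}
The curve $C_\ell\cap X^\circ$ is cut out in $X_b$ by $n-1$ elements of $P$. Its closure in $X$ is therefore an analytic curve. Let $\nu\colon\Sigma\to X$ be the normalization of this closure. Regular functions on $W$ restrict to meromorphic functions on $\Sigma$, so we obtain a holomorphic map $\Sigma\to\bar C_\ell$. It is injective outside a discrete set, hence it is an open embedding.

By Lemma \ref{lm:mass} we can apply Theorem \ref{thm:gap}. A domain in a compact Riemann surface is parabolic only if its complement is polar. So the compact set $\bar C_\ell\smallsetminus\Sigma$ is polar, and in particular totally disconnected. If it has at least $k$ points, it splits into $k$ nonempty compact pieces with disjoint neighborhoods. Then $\{u\circ\nu>t_0\}$ has at least $k$ components for $t_0$ large. Theorem \ref{thm:gap} bounds $k$, so $\bar C_\ell\smallsetminus\Sigma$ is finite.

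It remains to check that $\Sigma\cap C_\ell\subset X^\circ$ for almost every $\ell$. Let $\bar W$ be a smooth projective completion of $W$. Let $G$ be the normalization of the closure of the graph of $j$ in $X\times\bar W$, with projections $\pi\colon G\to X$ and $j'\colon G\to\bar W$. Let $Z\subset G$ be the union of the singular locus of $G$ and the critical locus of $j'$. The map $j'$ is injective on a dense open set, so it cannot ramify along a divisor that it does not contract. Hence $j'(Z)$ is a countable union of submanifolds of codimension at least two, and $C_\ell$ avoids it for almost every $\ell$.

For such $\ell$, let $z\in\Sigma\cap C_\ell$. The point $(\nu(z),z)$ lifts to a point $q\in G\smallsetminus Z$. Near $q$ we have $\pi^*s_0=j'^*s_0$, and the right-hand side does not vanish at $q$. So $s_0(\nu(z))\ne0$. The map $j$ is therefore defined at $\nu(z)$, and by continuity its value there is $z\in W$. This means that $z\in X^\circ$.
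\end{proof}

\begin{thm}\label{thm:open}
The subset $X^\circ\subset W$ is Zariski open.
\end{thm}

\begin{proof}
Let $\Delta\subset\PP^n$ be a hypersurface containing the hyperplane at infinity and the branch locus of $x$. Consider the compact set
\[
E=\Delta\cup x(W\smallsetminus X^\circ).
\]
In a small ball of $\PP^n\smallsetminus\Delta$, the complement of $E$ is an intersection of $d$ Stein open sets. Thus $\PP^n\smallsetminus E$ is locally Stein in the Stein manifold $\PP^n\smallsetminus\Delta$, and so it is Stein.

The lines that meet $x(X^\circ)$ form an open family which covers $\PP^n$. By Proposition \ref{prop:slices}, almost all of them meet $E$ in a finite set. Fubini's theorem shows that $E$ has measure zero, and that there is a point $o\notin E$ such that almost every line through $o$ meets $E$ in a finite set. Projection from $o$ makes $\PP^n\smallsetminus\{o\}$ a line bundle over $\PP^{n-1}$, in which $E$ is compact. By Theorem \ref{thm:ON} the set $E$ is analytic, and by Chow's theorem it is algebraic.

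Thus $W\smallsetminus X^\circ$ is contained in an algebraic hypersurface $D\subset W$. Let $D'$ be the union of the components of $D$ that are disjoint from $X^\circ$. By the extension theorems of Thullen and Hartogs, every holomorphic function on $X^\circ$ extends to $W\smallsetminus D'$. Since $X^\circ$ is Stein, it equals $W\smallsetminus D'$.
\end{proof}

\subsection{Compactification}

\begin{num}
By Theorem \ref{thm:open} we can shrink $W$ in \ref{num:chart} so that $X^\circ=W$. Hence $X$ is covered by \emph{charts}: open sets $X_b$, with $b\in P$ homogeneous of positive degree, which are affine varieties with function field $\cK$ and whose regular functions have the form $a/b^k$ with $a\in P$. Conversely, every function of this form is rational and holomorphic on $X_b$, hence regular. Two charts meet in $X_{bb'}$, which is a principal open subset of each. So the algebraic structures of the charts are compatible.
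\end{num}

\begin{prop}\label{prop:compactification}
The manifold $X$ is covered by finitely many charts. It is the complement of a normal crossing divisor $B$ in a smooth projective variety $Y$ with function field $\cK$.
\end{prop}

\begin{proof}
Let $X'$ be a finite union of charts. Its complement $Z$ is an analytic subset of $X$. Suppose that $Z$ is nonempty, of dimension $e$. Both $X$ and the algebraic variety $X'$ have finite-dimensional cohomology with compact support; for $X$ this follows from \ref{num:setup}. The exact sequence
\[
H^{2e}_c(X,\RR)\longrightarrow H^{2e}_c(Z,\RR)\longrightarrow H^{2e+1}_c(X',\RR)
\]
shows that $Z$ has finitely many irreducible components of dimension $e$. Adding one chart that meets each of them, we lower the dimension of $Z$. The first assertion follows by induction.

Now take a finite cover by charts $X_{b_i}$. Replacing the $b_i$ by powers, we may assume that they lie in the same space $P_m$, and that the coordinate ring of $X_{b_i}$ is generated by finitely many functions $a_{ij}/b_i$ with $a_{ij}\in P_m$. The sections $b_i$ and $a_{ij}$ embed $X$ as a locally closed subvariety of a projective space. Resolution of singularities provides $(Y,B)$.
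\end{proof}

\begin{thm}\label{thm:quasiaffine}
The variety $X$ is quasi-affine, and its ring of regular functions is $P_0$. The bundle $K^{-1}$ is generated by finitely many sections of polynomial growth in $\tau$.
\end{thm}

\begin{proof}
Fix $0\neq s_0\in P_1$ and a transcendence basis $x$ of $\cK$. If $q\ne0$ is a polynomial in $n$ variables, the polar divisor of $q(x)$ on $Y$ has degree $O(\deg q)$ with respect to a fixed polarization, and so does its divisor of zeros. Hence $|\ord_Dq(x)|=O(\deg q)$ for each component $D$ of $B$. We apply this to the coefficients of the relation that Proposition \ref{prop:field} gives for $s/s_0$, where $s\in P_1(\lambda)$. It follows that $s$ has a pole of order $O(1+\lambda)$ along $B$. On $X$ it is regular, by Lemma \ref{lm:rational}.

Let $y\in X$. By the above and \ref{num:L2}(1), there is an integer $c$ such that $K_Y+ckB$ realizes all $k$-jets at $y$ for every $k\ge1$. Theorem \ref{thm:ELMNP} gives
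\[
\epsilon\Big(\Big\|B+\frac1{ck}K_Y\Big\|;y\Big)\ge\frac1c .
\]
Letting $k\to\infty$, we find that $y\notin\mathbf B_+(B)$. Thus, for every line bundle $L$ on $Y$, some $L\otimes\cO(kB)$ has a section that does not vanish at $y$. In other words, $L|_X$ is generated by regular sections.

Taking $L=\cO(-H)$, where $H$ is an effective ample divisor that avoids $y$, we obtain a regular function $f$ on $X$ that vanishes along $H\cap X$ but not at $y$. Then $X_f$ is an open subset of the affine variety $Y\smallsetminus H$. A variety covered by quasi-affine open sets of the form $X_f$ is quasi-affine. Taking $L=K_Y^{-1}$, we obtain finitely many regular sections $\sigma_1,\dots,\sigma_r$ that generate $K^{-1}$.

Elements of $P_0$ are rational and holomorphic, hence regular. Conversely, let $f$ be regular, and let $(X_{b_i})$ be a finite cover by charts. Then $fb_i^k\in P$ for $k$ large, and Lemma \ref{lm:division} gives $f\in P_0$. Finally, choose finitely many $s_j\in P_1$ without common zeros on $\{u=1\}$. The functions $\sigma_is_j$ are regular, so they lie in $P_0$. A second application of Lemma \ref{lm:division} shows that each $\sigma_i$ has polynomial growth.
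\end{proof}

\subsection{Affineness}

\begin{proof}[Proof of the Main Theorem]
Let $\sigma_1,\dots,\sigma_r$ be the anticanonical sections of Theorem \ref{thm:quasiaffine}. Consider the K\"ahler form $\omega=dd^ce^\varphi=dd^c\tau$, and put
\[
\psi=\frac12\log\sum_i|\sigma_i|_\omega^2 .
\]
This function is smooth, since the $\sigma_i$ have no common zero. If $f_i$ is the coefficient of $\sigma_i$ in a local holomorphic frame, then
\[
\Ric(\omega)+dd^c\psi=i\partial\bar\partial\log\sum_i|f_i|^2\ge0 .
\]
On $X^+$ we have $\omega=\tau\beta$, so $|\sigma_i|^2_\omega=\tau^n|\sigma_i|^2$. Therefore $\psi\le a\varphi+b$ for suitable constants. Together with \eqref{eq:volume} and \ref{num:setup}, this verifies the hypotheses of Theorem \ref{thm:Demailly}.

We obtain an affine algebraic structure $X_{\mathrm{aff}}$ on the manifold $X$ for which the elements of $P_0$ are regular. By Theorem \ref{thm:quasiaffine}, finitely many elements of $P_0$ embed the variety $X$ in an affine space. Hence the identity map $X_{\mathrm{aff}}\to X$ is a bijective morphism of smooth complex varieties, and so it is an isomorphism. Thus $X=\Spec P_0$.
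\end{proof}

\begin{cor}
Let $(X,\tau)$ and $(X',\tau')$ be manifolds with Monge--Amp\`ere exhaustions. A holomorphic map $F\colon X\to X'$ with $\tau'\circ F\le C(1+\tau)^k$ for some $C$ and $k$ is a morphism of affine varieties.
\end{cor}

\begin{proof}
Pullback by $F$ preserves polynomial growth.
\end{proof}

\section{Examples}

\subsection{Exhaustions given near infinity}

\begin{num}\label{num:gluing}
On a Stein manifold, the hypothesis of the Main Theorem only concerns a neighborhood of infinity. Suppose that $u$ is smooth outside a compact set, tends to $+\infty$ at infinity, solves \eqref{eq:MA}, and has regular and strictly pseudoconvex level sets. Then $e^u$ is strictly plurisubharmonic there. Choose a positive, smooth, convex, nondecreasing function $\chi$ that is constant on a long initial interval and equals the identity for large arguments. Choose also a smooth strictly plurisubharmonic function $h\ge0$ on $X$, and a compactly supported cut-off function $\eta\ge0$ that equals $1$ on a sufficiently large compact set. For $\varepsilon>0$ small, $\tau=\chi(e^u)+\varepsilon\eta h$ is a Monge--Amp\`ere exhaustion, and $\log\tau=u$ near infinity.
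\end{num}

\begin{ex}\label{ex:weights}
Given $a_1,\dots,a_n>0$, define $u$ on $\CC^n\smallsetminus\{0\}$ by $\sum_j|z_j|^2e^{-2a_ju}=1$. Its level sets are ellipsoids, and it solves \eqref{eq:MA} with leaves $\zeta\mapsto(e^{a_j\zeta}z_j)_j$. If the $a_j$ are linearly independent over $\mathbb Q$, a general Reeb orbit is dense in an $n$-dimensional torus. So the hypothesis of \cite{BL} on the foliation can fail already on $\CC^n$.
\end{ex}

\begin{ex}\label{ex:tubes}
Let $M$ be a closed connected Riemannian manifold whose adapted complex structure is defined on all of $TM$. The function $|v|^2$ is strictly plurisubharmonic, and $u(v)=|v|$ solves \eqref{eq:MA} off the zero section \cite{LS,GS}. By \ref{num:gluing} the Main Theorem applies. The regular functions on $TM$ are the holomorphic functions of at most exponential growth in $|v|$.
\end{ex}

\subsection{The role of strict plurisubharmonicity}

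\begin{ex}
Let $S=\{z_1,z_2,\dots\}\subset\CC\smallsetminus\{0\}$ be an infinite countable compact set. On $X=\CC\smallsetminus S$ consider
\[
\tau(z)=|z|^2\prod_{k\ge1}|z-z_k|^{-2^{-k}} .
\]
This is a smooth subharmonic exhaustion, and $\log\tau$ is harmonic away from $0$. It is strictly subharmonic outside the discrete set of critical points of $\log\tau$. Yet $X$ has infinitely many ends, so it is not algebraic. Thus strictness cannot be dropped from the definition of a Monge--Amp\`ere exhaustion.
\end{ex}

\end{document}
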